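\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{ABCtheorem}{Theorem}
\renewcommand{\theABCtheorem}{\Alph{ABCtheorem}}
\newtheorem{ABCcorollary}[ABCtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Ai}{Ai}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\de}{\partial}
\newcommand{\ka}{\kappa}
\newcommand{\K}{\mathcal K}
\newcommand{\Pc}{\mathcal P}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\fc}{\mathfrak c}
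\numberwithin{equation}{section}

\begin{document}

\title[Modulations of the line soliton of KP-II]{On the modulations of the line soliton of the KP-II equation: wave breaking and entropy solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study line solitons of the KP-II equation whose amplitude and slope vary slowly along the crest. The variations may be of order one and need not decay at infinity.

We prove that the crest follows an entropy solution of a $2\times2$ system of conservation laws, the Leroux system, and we give an explicit variational formula for this solution. This justifies the soliton modulation equations and determines their continuation for all times after wave breaking. Outside a countable set of space-time points, the wave looks like a line soliton where the entropy solution is continuous, and like a resonant $Y$-soliton where it has a shock.

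We deduce that the line soliton is stable under small bounded perturbations with no decay in the transversal direction, and that under stationary ergodic perturbations the wave converges to a line soliton with a deterministic amplitude.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{KP}\tag{KP-II}
u_t-6uu_x+u_{xxx}+3\de_x^{-1}u_{yy}=0
\end{equation}
on $\R^2_{x,y}$. Set $\theta_p(t,x,y):=px+p^2y-4p^3t$ and $\ph^\lambda(x):=-2\lambda^2\sech^2(\lambda x)$. For each pair $\ka_1<\ka_2$ there is a \emph{line soliton}
\begin{equation}\label{soliton}
-2\de_x^2\log\big(1+e^{\theta_{\ka_1}-\theta_{\ka_2}}\big)=\ph^\lambda\big(x-qy-(4\lambda^2+3q^2)t\big),\qquad \lambda:=\frac{\ka_2-\ka_1}2,\quad q:=-(\ka_1+\ka_2).
\end{equation}
We write $\ph:=\ph^1$.

The crest of a line soliton is infinitely long, and its distant parts can carry different parameters. The resulting modulations are the main difficulty in the stability theory of Mizumachi \cite{Miz1,Miz2,Miz3}, and they lie behind the codimension-1 condition found by Pompili \cite{Pom} for the B\"acklund transform. These works treat modulations that are small and vanish as $|y|\to\infty$. For modulations of order one there is a formal theory, which predicts a hyperbolic system for $(\ka_1,\ka_2)$. Solutions of that system break in finite time, and the derivation does not say how to continue them.

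We prove that the formal theory is correct, and we find the continuation. Although \eqref{KP} is conservative and reversible, the crest selects an entropy solution. At each shock it sheds a new line soliton, which takes the place of viscosity.

\subsection{Description of the problem and fundamental objects}

\subsubsection{The modulation equations}
The formal equations for slowly varying parameters $\ka_j=\ka_j(t,y)$ are
\begin{equation}\label{mod}
\de_t\ka_1+4(2\ka_1+\ka_2)\de_y\ka_1=0,\qquad \de_t\ka_2+4(\ka_1+2\ka_2)\de_y\ka_2=0.
\end{equation}
For smooth solutions they amount to
\begin{equation}\label{gas}
q_t=(4\lambda^2+3q^2)_y,\qquad (\lambda^3)_t=6(q\lambda^3)_y.
\end{equation}
The first law is kinematic. The second is conservation of the $L^2$ norm, as $\int(\ph^\lambda)^2dx=\frac{16}3\lambda^3$. This is isentropic gas dynamics with density $\lambda^3$, velocity $-6q$ and exponent $5/3$. With $r:=-\ka_1\ka_2=\lambda^2-q^2/4$, another conservative form of \eqref{mod} is the \emph{Leroux system}
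\begin{equation}\label{Ler}\tag{$\mathcal L$}
q_t=4(q^2+r)_y,\qquad r_t=4(qr)_y .
\end{equation}
The two forms have different shocks, and we shall see that \eqref{KP} chooses \eqref{Ler}. By an \emph{entropy solution} we mean a bounded weak solution of \eqref{Ler} that satisfies Oleinik's inequalities $\de_y\ka_j\le C/t$, $j=1,2$. In Section \ref{sec:var} we attach to the initial data an explicit entropy solution, which we call the \emph{variational solution}. It comes with a function $X(t,y)$, the predicted position of the crest, such that $X_y=q$ and $X_t=4\lambda^2+3q^2$. It agrees with the classical solution of \eqref{mod} as long as the latter exists.

\subsubsection{Modulated solitons}
Fix arbitrary constants $0<m<M<\gamma$.

\begin{definition}\label{def:mod}
A \emph{$\delta$-modulated soliton} is a function
\[
u_0(x,y)=\ph^{\lambda(y)}(\xi)+g(x,y),\qquad \xi:=x-X_0(y),\qquad X_0'=q,
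\]
where $\lambda,q$ are given by \eqref{soliton}, the functions $\ka_1(y),\ka_2(y),g(x,y)$ are smooth, and
\[
m\le-\ka_1\le M,\qquad m\le\ka_2\le M,\qquad |\ka_1'|,|\ka_2'|\le\delta,\qquad |\de_x^jg|\le\delta e^{-\gamma\xi_+}\quad(j=0,1,2).
\]
\end{definition}

Nothing is assumed as $|y|\to\infty$, and $g$ need not decay behind the crest. The Galilean symmetry of \eqref{KP} adds a constant to both $\ka_j$. Up to this symmetry, the bounds on $\ka_j$ only say that they are bounded and that $\sup\ka_1<\inf\ka_2$. For a symmetric $V$-shaped crest, the last condition is Miles's threshold between Mach reflection and regular reflection \cite{Miles}.

Such data have infinite energy. Let $\vartheta\in C_c^\infty(\R^2)$ be equal to $1$ near the origin. We show that the standard global solutions with data $\vartheta(x/N,y/N)u_0$ converge as $N\to\infty$, locally uniformly on $[0,\infty)\times\R^2$, to a limit $u$ independent of $\vartheta$. We call $u$ \emph{the solution with datum $u_0$}. It has the form $u=-2\de_x^2\log\tau$, with $\tau\to1$ as $x\to+\infty$. Guided by \eqref{soliton}, we define the \emph{crest} $\alpha(t,y)$ as the largest $x$ such that $\tau(t,x,y)=2$. It is well defined and continuous for large $t$.

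\subsection{Context and previous work}

\subsubsection{Stability of the line soliton}
The question goes back to \cite{KP}. Well-posedness around $\ph$ was proved in \cite{MST}, stability on the cylinder in \cite{MT}, and stability on the plane in \cite{Miz1,Miz2,Miz3}. In the last three papers the small modulations obey a damped wave equation with Burgers-type nonlinearities. Pompili \cite{Pom} used the Miura map to reach $L^2$ regularity on a codimension-1 manifold of data. For multisolitons, see \cite{Wu} for an inverse scattering approach and \cite{Miz4} for the spectral stability of $Y$-solitons.

\subsubsection{Modulation theory}
Equations \eqref{mod} come from the geometrical optics of solitons \cite{OS,Neu} and from Whitham theory \cite{ABW,GKP}. They were applied to bent and truncated solitons in \cite{RMBH}. In \cite{RHB}, jump conditions for \eqref{mod} were read off from the $Y$-soliton and shown to reproduce Miles's theory of Mach reflection; see also \cite{WH}. These works are formal and numerical, and we know of no earlier justification of \eqref{mod} for modulations of order one. The Leroux system belongs to Temple's class \cite{Tem,Ser}. For the uniqueness of entropy solutions in that class, which we do not need, see \cite{BG}.

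\subsubsection{The Airy line ensemble}
Quastel and Remenik \cite{QRe} found that distribution functions of the KPZ fixed point solve \eqref{KP}. Quastel and Rodriguez \cite{QRo} recently solved the initial value problem by a path integral over the Airy line ensemble. Their representation is our starting point. We also borrow three ideas. Extracting solitons from a dominant finite-rank part of a Marchenko kernel is Khruslov's method \cite{Khr,AKK}. Lemma \ref{lem:dich} is an instance of exponential separation for parabolic equations \cite{HP}. The shape of our optimal paths is that of the tangent method for upper tail large deviations \cite{GH,DDV}.

\subsection{Strategy, main results, and structure of the paper}

The function $\tau$ is a Fredholm determinant, whose kernel is built from the propagator of the Lax operator $\de_y-\de_x^2+u_0$. The argument has three steps.
\begin{itemize}
\item A Miura map shows that this propagator has rank one, up to an exponentially smaller remainder.
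\item Near the crest and ahead of it, the kernel inherits this structure. So $\tau\approx1+\int_x^\infty\psi\psi^*$, where $\psi,\psi^*$ solve the Lax system with zero potential and its adjoint.
\item Laplace's method gives the growth of $\psi$ and $\psi^*$ as two extremal problems. They solve \eqref{Ler}, much as the Lax--Oleinik formula solves Burgers' equation.
\end{itemize}

The first theorem concerns the hyperbolic scaling. The model case is the datum
\begin{equation}\label{model}
u_0^\eps(x,y)=\ph^{\lambda_0(\eps y)}\big(x-\eps^{-1}X_0(\eps y)\big),
\end{equation}
but the limiting parameters are allowed to be merely measurable.

\begin{ABCtheorem}[Validity of modulation theory for all times]\label{thmA}
Let $u_0^\eps$ be $\delta_\eps$-modulated solitons with $\delta_\eps\to0$ as $\eps\to0$. Assume that $X_0^\eps(0)=0$ and that their parameters satisfy $\ka_j^\eps(y/\eps)\to\ka_j^0(y)$ for a.e.\ $y$. Let $(\ka_1,\ka_2)$ and $X$ be the variational solution of \eqref{Ler} with data $(\ka_1^0,\ka_2^0)$ and $X(0,0)=0$. Let $t>0$, $y\in\R$, $\eps y_\eps\to y$, and set $z_\eps:=(t/\eps,\alpha^\eps(t/\eps,y_\eps),y_\eps)$.
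\begin{enumerate}[label=\rm(\alph*)]
\item We have $\eps\,\alpha^\eps(t/\eps,y_\eps)\to X(t,y)$.
\item If $\ka_1(t,\cdot)$ and $\ka_2(t,\cdot)$ are continuous at $y$, then $u^\eps(z_\eps+\cdot)$ converges locally uniformly on $\R^3$ to the line soliton \eqref{soliton} with parameters $\ka_j(t,y)$.
\item At all other points $(t,y)$, with countably many exceptions, exactly one of the $\ka_j$ jumps. Let $\ka_j^\pm:=\ka_j(t,y\pm)$. Then $y_\eps$ can be chosen so that $u^\eps(z_\eps+\cdot)$ converges locally uniformly on $\R^3$ to the $Y$-soliton
\[
-2\de_x^2\log\Big(1+\tfrac12e^{\theta_{\ka_1^-}-\theta_{\ka_2^-}}+\tfrac12e^{\theta_{\ka_1^+}-\theta_{\ka_2^+}}\Big).
\]
\end{enumerate}
\end{ABCtheorem}

For periodic modulations we also control the whole region behind the crest. The error is bounded by the loss of $\lambda^3$ at the shocks.

\begin{ABCcorollary}\label{corB}
Let $u^\eps_0$ be given by \eqref{model}, with $\ka_1^0,\ka_2^0$ smooth and $1$-periodic. For every $t>0$,
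\[
\limsup_{\eps\to0}\int_0^1\!\!\int_\R\Big|u^\eps\Big(\frac t\eps,\,x+\alpha^\eps\Big(\frac t\eps,\frac y\eps\Big),\,\frac y\eps\Big)-\ph^{\lambda(t,y)}(x)\Big|^2dx\,dy\le\frac{16}3\int_0^1\big(\lambda_0(y)^3-\lambda(t,y)^3\big)dy .
\]
The right-hand side vanishes as long as \eqref{mod} has a classical solution.
\end{ABCcorollary}

The next theorem has no scaling parameter. It describes a fixed solution for all large times, with bounds that are uniform in the datum.

\begin{ABCtheorem}[Long time dynamics]\label{thmC}
There are $\delta_0,C>0$ with the following property. To each $\delta$-modulated soliton $u_0$ with $\delta\le\delta_0$ corresponds a function $W_0(y)$ with $|W_0'+\ka_1\ka_2|\le C\delta$. Let $\lambda(t,y)$ and $X(t,y)$ come from the variational solution with data $(q,r)=(X_0',W_0')$ and $X(0,\cdot)=X_0$. For every $\eta>0$ there are $t_0,c>0$, independent of $u_0$, such that for all $t\ge t_0$ and $y_0\in\R$,
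\[
|\alpha(t,y_0)-X(t,y_0)|\le\eta t,\qquad \frac1t\int_{y_0}^{y_0+t}\sup_{x\ge\alpha(t,y)-ct}\big|u(t,x,y)-\ph^{\lambda(t,y)}(x-\alpha(t,y))\big|\,dy\le\eta .
\]
\end{ABCtheorem}

The average in $y$ cannot be replaced by a supremum, because of the $Y$-solitons. For small modulations these are weak, and we obtain uniform stability.

\begin{ABCcorollary}[Stability under non-decaying perturbations]\label{corD}
Let $\gamma>1$ and $\eta\in(0,1)$. There is $\delta>0$ such that the following holds for the solution with datum $\ph+g$, whenever $g$ is smooth and $|\de_x^jg(x,y)|\le\delta e^{-\gamma x_+}$ for $j=0,1,2$.
\begin{enumerate}[label=\rm(\alph*)]
\item For all $t\ge0$ and $y\in\R$ there is $a$ with $|a-4t|\le\eta t$ such that
\[
|u(t,x,y)-\ph(x-a)|\le\eta\qquad\text{for all }x\ge\eta t-1/\eta .
\]
\item If $g$ is a stationary ergodic random field in $y$, there is a deterministic $\bar\lambda=1+O(\delta)$ such that almost surely, for every $L>0$,
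\[
\lim_{t\to\infty}\ \sup_{|y|\le Lt}\ \sup_{x\ge\eta t}\big|u(t,x,y)-\ph^{\bar\lambda}(x-\alpha(t,y))\big|=0 .
\]
\end{enumerate}
\end{ABCcorollary}

Let us state the limits of these results. After breaking, we do not follow the reflected solitons far behind the crest. Our perturbations decay exponentially ahead of the crest, so Corollary \ref{corD} does not contain the stability results quoted above. Finally, our solutions are the limits of finite-energy solutions, and we do not study uniqueness in other classes, such as that of \cite{MST}.

\subsubsection{Structure of the paper}
Section \ref{sec:prel} constructs the solution. Section \ref{sec:miura} studies the Lax operator of a modulated soliton, and Section \ref{sec:var} the variational solution. Section \ref{sec:tau} contains the asymptotics of $\tau$, from which the main results are deduced in Section \ref{sec:proofs}. Appendix \ref{app} contains the proofs concerning the Airy line ensemble.

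\subsection{Notation}
We write $z=(t,x,y)$, $T:=12t$ and $x_\pm:=\max\{\pm x,0\}$. The trace norm and the Hilbert--Schmidt norm are $\|\cdot\|_1$ and $\|\cdot\|_2$. The pairing $\langle\cdot,\cdot\rangle$ is bilinear, and $\psi\otimes\psi^*$ is the operator $\langle\psi^*,\cdot\rangle\psi$. For a bounded function $f(x,y)$, we denote by $U_f(b,a)$, $a\le b$, the propagator on $L^2(\R)$ of
\begin{equation}\label{heat}
\phi_y=\phi_{xx}-f\phi .
\end{equation}
Constants may depend on $m,M,\gamma$.

\section{Preliminaries: the \texorpdfstring{$\tau$}{tau} function}\label{sec:prel}

We use the following facts \cite{Bou,KPV}; see also \cite[Section 4.1]{Pom}. For every integer $k\ge0$, \eqref{KP} is globally well-posed in $H^k(\R^2)$ and the KdV equation is globally well-posed in $H^k(\R)$. The $L^2$ norm is conserved, and the solution in $C([0,t_0];H^k)$ depends real-analytically on the datum.

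For $t>0$ and any $p<y/T$, let
\begin{equation}\label{A}
A(t,x,y):=\frac1{2\pi}\int_\R e^{\theta_{p+i\nu}(t,x,y)}d\nu=T^{-1/3}e^{\frac{xy}T+\frac{2y^3}{3T^2}}\Ai\big(T^{-1/3}(x+y^2/T)\big).
\end{equation}
This function solves $A_y=A_{xx}$ and $A_t=-4A_{xxx}$. From
\begin{equation}\label{taylor}
\theta_{p+i\nu}=\theta_p+i\nu\,\de_p\theta_p-(y-Tp)\nu^2+4it\nu^3
\end{equation}
we get, for complex $x$ with bounded imaginary part,
\begin{equation}\label{Abound}
|A(t,x,y)|\le Ce^{\theta_p(t,\operatorname{Re}x,y)}\qquad\text{if }y-Tp\ge1 .
\end{equation}

Let $(\mathcal A_i(s))_{i\ge1}$ be the stationary Airy line ensemble, that is, the determinantal family of continuous curves with the extended Airy kernel \cite{PS,CH}. Given $z=(t,x,y)$, set
\[
I[f]:=\sum_{i\ge1}\int_\R f\Big(x+\frac{s^2}T-T^{1/3}\mathcal A_i(T^{-2/3}s),\ y+s\Big)ds,\qquad \tau[f](z):=\E\,e^{-I[f]} .
\]
Suppose that $f$ is supported in $\{x\le E(y)\}$ for a Lipschitz function $E$. Let $\sA(s)$ and $\sB(s)$ be the operators from $L^2(\R_{x'})$ to $L^2((0,\infty)_\sigma)$ with kernels
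\[
A(t,x+\sigma-x',y-s)\mathbf 1_{x'\le E(s)},\qquad A(t,x+\sigma-x',s-y)\mathbf 1_{x'\le E(s)},
\]
respectively. By \eqref{Abound},
\begin{equation}\label{HS}
\|\sA(s)\|_2\le C|p|^{-1}e^{\theta_p(t,\operatorname{Re}x-E(s),y-s)}\qquad\text{if }p<0,\quad y-s-Tp\ge1,
\end{equation}
and the same holds for $\sB(s)$ with $s-y$ in place of $y-s$. Writing $f(s)$ for multiplication by $f(\cdot,s)$, define
\begin{equation}\label{K}
K:=-\int_\R\sA(s)f(s)\sB(s)^{\mathsf T}ds+\iint_{a<b}\sA(b)f(b)U_f(b,a)f(a)\sB(a)^{\mathsf T}da\,db .
\end{equation}

\begin{proposition}[Airy representation]\label{prop:airy}
Let $f\in C_c^\infty(\R^2)$. Then $\tau[f]=\det(1+K)$, and $-2\de_x^2\log\tau[f]$ is the solution of \eqref{KP} with datum $f$.
\end{proposition}

This representation is due to Quastel and Rodriguez \cite{QRo}; see \cite{BCR} for determinants of this type. We include a proof in Appendix \ref{app}, to fix the normalization and to identify the formula with the solution of \cite{Bou}.

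Let $w(x,y):=\exp(-\frac m2(x-M|y|)_+)$. We call a smooth function $f$ \emph{admissible with constant $B$} if $|\de_x^jf|\le Bw$ for $j=0,1,2$. Modulated solitons with $\delta\le1$ are admissible, with a uniform constant if $X_0(0)=0$. The next lemma is also proved in Appendix \ref{app}.

\begin{lemma}\label{lem:mom}
Let $\beta>0$ and $\ell:=1+t+x_-+|y|$.
\begin{enumerate}[label=\rm(\alph*)]
\item On sets where $\ell$ is bounded, $\E e^{\beta I[w]}$ is bounded, and $\E I[w\mathbf 1_{|\cdot|>R}]\to0$ uniformly as $R\to\infty$.
\item For $t\ge1$ we have $\log\E e^{\beta I[w]}\le C\ell^C$.
\end{enumerate}
\end{lemma}

\begin{proposition}\label{prop:adm}
Let $f,\tilde f,f_n$ be admissible with the same constant $B$. Below, $j$ ranges over $0,1,2$.
\begin{enumerate}[label=\rm(\alph*)]
\item If $\de_x^jf_n\to\de_x^jf$ locally uniformly, then $\de_x^j\log\tau[f_n]\to\de_x^j\log\tau[f]$ uniformly on sets where $\ell$ is bounded.
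\item If $|\de_x^j(f-\tilde f)|\le\eta w$, then $|\de_x^j\log\tau[f]-\de_x^j\log\tau[\tilde f]|\le C\eta\ell^C$ for $t\ge1$.
\item If $f$ is supported in $\{x\le E(y)\}$ with $E$ Lipschitz, then $\tau[f]=\det(1+K)$.
\item We have $-2\de_x^2\log\tau[\ph]=\ph(x-4t)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Since $\de_xI[f]=I[f_x]$, each $\de_x^j\tau[f]$ is the expectation of $e^{-I[f]}$ times a polynomial in $I[f_x]$ and $I[f_{xx}]$. All these variables are bounded by $BI[w]$. By Lemma \ref{lem:mom}(a), they have uniformly bounded exponential moments, and $\E I[|\de_x^j(f_n-f)|]\to0$ uniformly. H\"older's inequality gives $\de_x^j\tau[f_n]\to\de_x^j\tau[f]$, and Jensen's inequality bounds $\tau$ from below.

(b) Let $f_s:=\tilde f+s(f-\tilde f)$ for $s\in[0,1]$, and let $\E_s$ be the expectation tilted by $e^{-I[f_s]}/\tau[f_s]$. Then
\[
\E_se^{I[w]}\le\big(\E e^{(B+1)I[w]}\big)^2\le e^{C\ell^C},\qquad\text{so}\qquad \E_sI[w]^k\le C\ell^C\quad(k\le3).
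\]
The derivative $\de_s\de_x^j\log\tau[f_s]$ is a sum of joint cumulants under $\E_s$, of order at most three. In each of them one entry is of the form $I[\de_x^i(f-\tilde f)]$ and the others are of the form $I[\de_x^if_s]$, with $i\le2$. The bound follows.

(c) Fix $z$. By \eqref{HS}, with $p=-1$ for $b\le y$ and $p=2(y-b)/T$ for large $b$, we have $\|\sA(b)\|_2\le Ce^{C|b|-cb_+^3}$. Likewise $\|\sB(a)\|_2\le Ce^{C|a|-ca_-^3}$. Also $\|U_f(b,a)\|\le e^{C(b-a)}$, and $\max\{b_+,a_-\}=\max\{|a|,|b|\}$ when $a\le b$. So \eqref{K} converges absolutely in trace norm. Apply Proposition \ref{prop:airy} to compactly supported truncations of $f$, and pass to the limit using dominated convergence and (a).

(d) By (a) and the continuity of the KdV flow, it is enough to show that $-2\de_x^2\log\tau[h]$ is the KdV solution with datum $h$, for $h\in C_c^\infty(\R_x)$. Let $h_N:=\vartheta(y/N)h(x)$, with $\vartheta\in C_c^\infty(\R)$ equal to $1$ near $0$. The proof of (a) shows that $\de_x^j\tau[\mu h_N]\to\de_x^j\tau[\mu h]$ locally uniformly in $\mu\in\C$. Hence the Taylor coefficients at $\mu=0$ of $-2\de_x^2\log\tau[\mu h_N]$ converge to those of $-2\de_x^2\log\tau[\mu h]$.

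By Proposition \ref{prop:airy}, the former are the terms of the Picard expansion for \eqref{KP}. Each is an integral of $\prod_i\widehat{h_N}(\xi_i,\eta_i)$ against a multiplier that is polynomially bounded in $\xi$. For a.e.\ $\xi$ this multiplier is continuous in $\eta$, and it equals the KdV multiplier at $\eta=0$. After the substitution $\eta\mapsto\eta/N$, dominated convergence shows that the limits are the Picard terms for KdV. So $-2\de_x^2\log\tau[\mu h]$ and the KdV solution with datum $\mu h$ have the same Taylor series at $\mu=0$. Both are real-analytic in $\mu\in\R$, hence they agree at $\mu=1$.
\end{proof}

By Proposition \ref{prop:airy} and part (a), the solution with an admissible datum $u_0$, as defined in the introduction, exists and equals $-2\de_x^2\log\tau[u_0]$. It is continuous on $[0,\infty)\times\R^2$, has initial value $u_0$, and satisfies $(u_t-3(u^2)_x+u_{xxx})_x+3u_{yy}=0$ in distributions.

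\section{The Miura map and the Lax operator of a modulated soliton}\label{sec:miura}

Let $\ka_j,\lambda,q,\xi$ be as in Definition \ref{def:mod}, and $r=-\ka_1\ka_2\ge m^2$. Set
\[
\ph_*:=\ph^{\lambda(y)}(\xi),\qquad \omega:=e^{-q\xi/2}\sech(\lambda\xi),\qquad \omega^*:=\tfrac\lambda2e^{q\xi/2}\sech(\lambda\xi).
\]
The last two functions are $O(e^{-m|\xi|})$, and $\langle\omega,\omega^*\rangle=1$. For constant parameters, $e^{ry}\omega$ solves \eqref{heat} with $f=\ph_*$, and $e^{-ry}\omega^*$ solves the adjoint equation.

\begin{lemma}[Exponential separation]\label{lem:dich}
Assume $|\ka_j'|\le\delta$ and $\|f-\ph_*\|_{L^\infty}\le\delta$, with $\delta>0$ small. There are a nonnegative solution $\chi\in C(\R,L^2)$ of \eqref{heat}, a nonnegative solution $\chi^*\in C(\R,L^2)$ of the adjoint equation, and a function $W$, such that $\langle\chi,\chi^*\rangle=1$ and
\begin{gather}
|W'-r|+\|e^{-W}\chi-\omega\|_{L^2_x}+\|e^{W}\chi^*-\omega^*\|_{L^2_x}\le C\delta,\label{dich1}\\
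\|U_f(b,a)-\chi(b)\otimes\chi^*(a)\|\le Ce^{C\delta(b-a)}\qquad(a\le b).\label{dich2}
\end{gather}
In particular,
\begin{equation}\label{dich3}
\log\|U_f(b,a)\|=W(b)-W(a)+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Consider the kink $v:=\omega_x/\omega=-q/2-\lambda\tanh(\lambda\xi)$. It satisfies $2v_x=\ph_*$ and the approximate Miura equation
\[
\rho:=v_y+v_{xx}-2vv_x=O_{L^\infty}(\delta).
\]
For a solution $\phi$ of \eqref{heat}, set
\[
\fc:=\langle\phi,\omega^*\rangle,\qquad h:=\phi_x-v\phi,\qquad N:=\|h\|_{H^{-1}} .
\]

The operator $\de_x-v$ has a right inverse $\mathcal R$ on $L^2$ with kernel $\pm\omega(\xi)/\omega(\xi')$, supported where $\xi'$ lies between $0$ and $\xi$. This kernel is $O(e^{-m|\xi-\xi'|})$. If $h=h_0+\de_xh_1$ with $h_0,h_1\in L^2$, then $h_1+\mathcal R(h_0+vh_1)$ is a preimage of $h$. The null space of $\de_x-v$ is spanned by $\omega$. Therefore
\begin{equation}\label{equiv}
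\|\phi-\fc\,\omega\|_{L^2}\le CN,\qquad \|\phi\|_{L^2}\sim|\fc|+N .
\end{equation}
Direct computations give $\omega^*_y+\omega^*_{xx}-\ph_*\omega^*=r\omega^*+O_{L^2}(\delta)$ and
\[
h_y-h_{xx}=-\rho\phi-(\de_x-v)\big((f-\ph_*)\phi\big).
\]
The heat semigroup is a contraction on $H^{-1}$. Hence, with $N'$ the upper Dini derivative,
\begin{equation}\label{cone}
|\fc'-r\fc|\le C\delta(|\fc|+N),\qquad N'\le C\delta(|\fc|+N).
\end{equation}

Take $C_1:=8C/m^2$, with $C$ as in \eqref{cone}, and assume $C_1\delta\le1$. If $N=C_1\delta\fc>0$, then
\[
(C_1\delta\fc-N)'\ge C_1\delta m^2\fc-4C\delta\fc>0 .
\]
So the cone $\{N\le C_1\delta\fc\}$ is forward invariant, and in it $|\fc'-r\fc|\le2C\delta\fc$. The solution with value $\omega$ at $y=-n$ is nonnegative and lies in the cone. Normalize it by $\fc(0)=1$, and take a weak limit along a subsequence $n\to\infty$. We get a nonnegative solution $\chi$ on $\R$ that lies in the cone. Set $W:=\log\langle\chi,\omega^*\rangle$. The bounds on $W'$ and $\chi$ in \eqref{dich1} follow from \eqref{equiv} and \eqref{cone}.

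The reflection $y\mapsto-y$ gives in the same way an adjoint solution $\chi^*=\fc^*(y)(\omega^*+O_{L^2}(\delta))$. The product $\langle\chi,\chi^*\rangle$ is constant and positive, and we normalize it to be $1$. Then $\fc^*=e^{-W}(1+O(\delta))$, which completes \eqref{dich1}.

Finally, suppose $\langle\phi,\chi^*\rangle=0$ at $y=a$, hence for all $y\ge a$. By \eqref{dich1} we have $|\fc|\le C\delta\|\phi\|_{L^2}$, so $\|\phi\|_{L^2}\sim N$ and $N'\le C\delta N$. The projection $\chi(a)\otimes\chi^*(a)$ is uniformly bounded, so \eqref{dich2} follows. Then \eqref{dich1} and \eqref{dich2} give \eqref{dich3}.
\end{proof}

The function $W_0$ in Theorem \ref{thmC} is the function $W$ for $f=u_0$. By \eqref{dich2}, every solution of \eqref{heat} that is $O(e^{m^2y/2})$ in $L^2$ as $y\to-\infty$ is a multiple of $\chi$. So $W_0$ is determined up to an additive constant, which plays no role.

\begin{remark}
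For $u_0=\ph+g$ with $g$ small and compactly supported, $e^{-y}\cosh(x)\chi$ solves the equation that defines the functional $\Phi$ of \cite[Section 5]{Pom}. Thus $\int_\R(W_0'-1)\,dy=\log(1+\Phi(g))$. The obstruction found there is the total mass of the second conserved density in \eqref{Ler}.
\end{remark}

\section{The variational solution of the modulation system}\label{sec:var}

Fix compact intervals $J_1\subset(-\infty,0)$ and $J_2\subset(0,\infty)$. Let $\Pc$ be the set of pairs of Lipschitz functions $(X_0,W_0)$ such that, for a.e.\ $s$, the polynomial
\[
P_0(p,s):=p^2+X_0'(s)p-W_0'(s)
\]
has one root in $J_1$ and one in $J_2$. These roots are the parameters $\ka_1,\ka_2$ of the state $(q,r)=(X_0',W_0')$. The condition prescribes the sign of $P_0$ at the endpoints of $J_1,J_2$, so it is convex in $(X_0',W_0')$. Hence the pairs in $\Pc$ that vanish at $0$ form a compact set for locally uniform convergence.

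For $t>0$ set
\[
X_*(t,y):=\max_s\Big\{X_0(s)-\frac{(y-s)^2}T\Big\},\qquad \Theta(p,s):=W_0(s)+\theta_p(t,x-X_0(s),y-s).
\]
When $x\ge X_*(t,y)$, the critical points of $\Theta(\cdot,s)$ are real for every $s$. They are
\[
p_\pm(s):=\frac{y-s\pm\sqrt{D(s)}}T,\qquad D(s):=(y-s)^2+T(x-X_0(s)),
\]
and
\begin{equation}\label{crit}
\Theta(p,s)=W_0(s)+8p^3t-p^2(y-s)\qquad\text{for }p=p_\pm(s).
\end{equation}
Define
\begin{gather*}
\Theta_1(s):=\Theta(\min\{p_-(s),0\},s),\qquad \Theta_2(s):=\Theta(\max\{p_+(s),0\},s),\\
S_1(z):=\max_b\Theta_1(b),\qquad S_2(z):=\min_a\Theta_2(a),\qquad S:=S_1-S_2 .
\end{gather*}
Let $\K_1(z)$ be the set of values $p_-(b)$ at the maximizers $b$, and $\K_2(z)$ the set of values $p_+(a)$ at the minimizers $a$. The construction commutes with translations and with dilations of $(t,x,y,s,X_0,W_0)$. The reflection of $y,s,p,W_0$ exchanges $\Theta_1$ and $-\Theta_2$, so we often treat only $\Theta_1$.

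\begin{lemma}\label{lem:geom}
\begin{enumerate}[label=\rm(\alph*)]
\item The extrema are attained, and $\K_j(z)\subset J_j$.
\item There is a unique $X(t,y)>X_*(t,y)$ such that $S>0$ for $X_*\le x<X$ and $S<0$ for $x>X$.
\item At $x=X$, every minimizer $a$ and every maximizer $b$ satisfy $a<b$ and $|a-y|+|b-y|\le Ct$.
\end{enumerate}
The functions $S_j$ and $X$ depend continuously on the point and on $(X_0,W_0)\in\Pc$, and the sets $\K_j$ are upper semicontinuous.
\end{lemma}

\begin{proof}
(a) By convexity,
\begin{equation}\label{minp}
\Theta_1(s)=\min\big\{\Theta(p,s):\ p\le0,\ p\le(y-s)/T\big\}.
\end{equation}
Taking $p=0$ for $s\le y$ and $p=2(y-s)/T$ for $s>y$, we find $\Theta_1(s)\le C-c|s|$, locally uniformly in $z$ and in the data. This gives the existence of maximizers and the continuity statements for $S_j$ and $\K_j$.

Put $k(s):=\min\{p_-(s),0\}$, a continuous function. Then $\Theta_1$ is locally Lipschitz, with $\Theta_1'(s)=-P_0(k(s),s)$ a.e. If $k(b)\notin J_1$, then $\Theta_1'$ has a strict constant sign near $b$, because $k\le0<\min J_2$. So $b$ is not a maximizer.

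(b) For $x>X_*$ and fixed $s$, the function $\Theta_1(s)$ is locally $C^{1,1}$ in $z$, with gradient
\begin{equation}\label{grad}
(\de_t,\de_x,\de_y)\Theta_1(s)=(-4k^3,k,k^2),\qquad k=k(s).
\end{equation}
So $S$ is locally Lipschitz there, and $\de_xS\in J_1-J_2$ is negative and bounded away from zero. It remains to show that $S>0$ at $x=X_*$. There $D(s_0)=0$ for some $s_0$. With $p_0:=p_\pm(s_0)$, \eqref{crit} gives $\Theta_1(s_0)-\Theta_2(s_0)=4|p_0|^3t\ge0$. Since $p_0$ cannot lie in both $J_1$ and $J_2$, the point $s_0$ is not optimal for both problems. Hence $S>0$. The function $X$ is then locally Lipschitz in $(t,y)$ and continuous in the data.

(c) Let $k:=p_-(b)<0$ and $l:=p_+(a)>0$. The right-hand side of \eqref{crit} is strictly increasing in $s$, so $p_-(s)\ne k$ for $s>b$. As $p_-(s)\to-\infty$ for $s\to+\infty$, we get $p_-(s)\le k$ for all $s\ge b$. Likewise $p_+(s)\ge l$ for all $s\le a$.

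Suppose $a\ge b$. Since $p_-(s)+p_+(s)=(y-s)/6t$, we obtain $y-b\ge6t(k+l)\ge y-a$. Also $W_0(b)\le W_0(a)$. By \eqref{crit},
\[
S\le8(k^3-l^3)t+6t(k+l)(l^2-k^2)=-2t(l-k)^3<0,
\]
which is false at $x=X$. So $a<b$. Finally, $k\le(y-b)/T$ and $l\ge(y-a)/T$ give $y-Tl\le a<b\le y+T|k|$.
\end{proof}

\begin{definition}\label{def:var}
Let $W(t,y):=S_1(t,X(t,y),y)$. The \emph{variational solution} with data $(X_0',W_0')$ is $(q,r):=(X_y,W_y)$. Its parameters $\ka_1(t,y)<\ka_2(t,y)$ are the roots of $p^2+qp-r$. We abbreviate $\K_j(t,y):=\K_j(t,X(t,y),y)$.
\end{definition}

Heuristically, $S$ is the gain of the first curve of the ensemble in Section \ref{sec:prel}. This curve leaves the parabola $x+s^2/T$ along a tangent, follows the initial crest from $a$ to $b$, and returns along another tangent.

\begin{proposition}\label{prop:ler}
\begin{enumerate}[label=\rm(\alph*)]
\item The variational solution is an entropy solution of \eqref{Ler} with the given data, and $X_t=4\lambda^2+3q^2$. For all $t>0$ and $y\in\R$,
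\[
\ka_j(t,y-)=\max\K_j(t,y),\qquad \ka_j(t,y+)=\min\K_j(t,y).
\]
\item Outside a countable set of points $(t,y)$, the set $\K_1(t,y)\cup\K_2(t,y)$ has at most three elements.
\item If \eqref{mod} has a Lipschitz solution on $[0,t_0]\times\R$ with the same data, then it is the variational solution.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $b$ be a maximizer at $(t,X(t,y),y)$, and $k:=p_-(b)$. At nearby points of the graph of $X$ we have $W\ge\Theta_1(b)$, with equality at $(t,y)$. By \eqref{grad}, the identities
\[
W_y=kX_y+k^2,\qquad W_t=kX_t-4k^3
\]
hold wherever the derivatives exist. They hold for $l\in\K_2(t,y)$ as well. So for each $t$ and a.e.\ $y$ we have $\K_j=\{\ka_j\}$, and a.e.
\[
X_t=4(q^2+r)=4\lambda^2+3q^2,\qquad W_t=4qr .
\]
By Lemma \ref{lem:geom}(c), \eqref{crit} and the equation defining $p_-(b)$, we have $|X-X_0(y)|+|W-W_0(y)|\le Ct$. Thus $X,W$ are Lipschitz up to $t=0$, and $(q,r)$ is a weak solution of the Cauchy problem.

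By scaling and compactness, $X-X_*\ge ct$ uniformly on $\Pc$. Hence, for a maximizer $b$, the Hessian of $z\mapsto\Theta_1(b)$ is $O(1/t)$ on a ball of radius $c't$ around the point of the graph. Let $0<\Delta:=y'-y\le c''t$, $k\in\K_1(t,y)$ and $k'\in\K_1(t,y')$. Let $\bar P(p)$ be the average of $p^2+qp-r$ over $[y,y']$. Comparing $W$ at each of the two points with the function $\Theta_1(b)$ that is optimal at the other, we get
\[
\bar P(k)\le C\Delta/t,\qquad \bar P(k')\ge-C\Delta/t .
\]
By convexity, $\bar P$ has roots $\bar\ka_j\in J_j$. It follows that $k\ge\bar\ka_1-C\Delta/t$ and $k'\le\bar\ka_1+C\Delta/t$. Hence $k'-k\le C\Delta/t$, which is Oleinik's inequality. Together with the upper semicontinuity of $\K_1$, it gives the formula for the one-sided limits. The case $j=2$ follows by reflection.

(b) Let $a,b$ be optimizers at $(t,X(t,y),y)$, with values $l,k$. The equation $\Theta_1(b)=\Theta_2(a)$ defines a function $x=X_{a,b}$ near $(t,y)$. It has Hessian $O(1/t)$, it touches $X$ from below at $(t,y)$, and its gradient there is $(4(k^2+kl+l^2),-(k+l))$. So $X$ is locally semiconvex, and this vector is a subgradient for all $k\in\K_1$, $l\in\K_2$.

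If we replace $k$ or $l$ by another element $p$ of the same set, the subgradient moves in the direction $(4(k+l+p),-1)$. Thus, if $\K_1\cup\K_2$ has at least four elements, the subdifferential has nonempty interior. For a semiconvex function on the plane this happens at countably many points at most.

(c) In this part, let $\ka_j$ denote the Lipschitz solution. It is constant along the $j$-th characteristics, so it takes values in $J_j$. Let $\tilde X,\tilde W$ be its potentials, and fix $(t,y)$. The bound $\tilde X_t>3\tilde X_y^2$, integrated along segments, gives $\tilde X>X_*$. We show that $S_1=\tilde W$ at $x=\tilde X(t,y)$. By reflection, $S_2=\tilde W$ too, and then $X=\tilde X$ and $W=\tilde W$.

The function $Z(p;t,y):=\theta_p(t,\tilde X,y)-\tilde W$ satisfies
\[
Z_y=(p-\ka_1)(p-\ka_2),\qquad Z_t=-4(p+\ka_1+\ka_2)Z_y,
\]
and $\Theta(p,s)-\tilde W(t,y)=Z(p;t,y)-Z(p;0,s)$. For $p\le0$, follow the curve $\dot y=4(2p+\ka_2)$ backwards from $(t,y)$ to a point $(0,s(p))$. Along it,
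\[
\dot Z=4(p-\ka_1)^2(p-\ka_2)\le0,
\]
and $y-s(p)>Tp$. By \eqref{minp}, $\Theta_1(s(p))\le\Theta(p,s(p))\le\tilde W$. The points $s(p)$ cover $[s(0),\infty)$. For $s<s(0)<y$ we have $\Theta_1(s)\le W_0(s)\le\Theta(0,s(0))\le\tilde W$. Hence $S_1\le\tilde W$.

For $p=\ka_1(t,y)$ the curve is a characteristic. Along it, $\dot Z(p')=-4(p'-p)^2(p'-\ka_2)$ for every $p'$. So $p$ is a critical point of $\Theta(\cdot,s(p))$ with critical value $\tilde W$, and it is $p_-(s(p))$ because $y-s(p)>Tp$. Hence $S_1=\tilde W$.
\end{proof}

The following condition will make the kernel $K$ nearly of rank one. Fix $\varrho>0$. We call $z$ \emph{good} if $x>X_*(t,y)$ and
\[
\mathcal E(z):=\max_{a,b}\big\{\Theta_1(b)-\Theta_2(a)-\varrho(b-a)_+\big\}<0 .
\]

\begin{lemma}\label{lem:good}
There is $c_0>0$, depending only on $J_1,J_2,\varrho$, such that all points with $x\ge X(t,y)-c_0t$ are good. If $(X_0,W_0)(s)=(0,\bar rs)$ with $\bar r>\varrho$, then all points with $x>4(\bar r-\varrho)t$ are good, $\K_2=-\K_1=\{\sqrt{\bar r}\}$, and $X=4\bar rt$.
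\end{lemma}

\begin{proof}
At $x=X$ we have $\Theta_1(b)-\Theta_2(a)\le0$, with equality only for optimizers. For those, $a<b$ by Lemma \ref{lem:geom}(c). So $\mathcal E<0$ at $x=X$. The function $\mathcal E$ is nonincreasing in $x$, and continuous in $x$ and in the data. Scaling to $t=1$ and compactness give $c_0$.

For linear data, $X_*=0$. When $x>0$ we have $p_-<0<p_+$, so $\Theta_1(b)\le\Theta(-k,b)$ and $\Theta_2(a)\ge\Theta(k,a)$ for every $k>0$. Taking $k^2=\bar r-\varrho$ gives $\mathcal E\le-2k(x-4k^2t)$. The remaining claims follow from Lemma \ref{lem:geom}(a), applied with intervals reduced to points, and Proposition \ref{prop:ler}(c).
\end{proof}

\section{The asymptotics of the \texorpdfstring{$\tau$}{tau} function}\label{sec:tau}

From now on $J_2=-J_1=[m/2,(M+\gamma)/2]$. We fix $\varrho\in(0,m^2)$, and take $\delta_0$ small depending on $m,M,\gamma,\varrho$. By \eqref{dich1}, the pair $(X_0,W_0)$ of a $\delta_0$-modulated soliton belongs to $\Pc$.

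In this section, $u_{0,n}$ are $\delta_0$-modulated solitons, $\tau_n:=\tau[u_{0,n}]$, and $u_n:=-2\de_x^2\log\tau_n$. We assume that $\eps_n\to0$ and that
\begin{equation}\label{blow}
\eps_n(X_{0,n},W_{0,n})(\cdot/\eps_n)\to(X_0,W_0)\in\Pc\qquad\text{locally uniformly.}
\end{equation}
The objects of Section \ref{sec:var} refer to the limit pair.

\begin{proposition}\label{prop:main}
Let $\eps_nz_n\to z$, where $z$ is good. Along a subsequence, there are numbers $\Lambda_n>0$ with $\eps_n\log\Lambda_n\to S(z)$, and probability measures $\mu_j$ on $\K_j(z)$, such that
\begin{equation}\label{asym}
\log\tau_n(z_n+\cdot)-\log(1+\Lambda_nQ)\to0,\qquad Q:=\iint\frac{e^{\theta_k-\theta_l}}{l-k}\,\mu_1(dk)\mu_2(dl),
\end{equation}
locally uniformly on $\R^3$, together with the first two $x$-derivatives. If $x>X(t,y)$, then $\log\tau_n$ and these derivatives tend to zero uniformly on the half line $z_n+\{0\}\times[0,\infty)\times\{0\}$.
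\end{proposition}

\begin{proof}
By translation we may assume that $y_n=0$ and $X_{0,n}(0)=W_{0,n}(0)=0$. We write $\eps=\eps_n$, and evaluate all operators at $z_n+\zeta$. Here $\zeta$ ranges over a compact subset of $\R\times\C\times\R$.

\smallskip
\textbf{Step 1: truncation.} Let $R:=\eps^{-1/4}$. Let $f$ be $u_{0,n}$ multiplied by a smooth cutoff in $\xi$, with values in $[0,1]$, equal to $1$ for $\xi\le R-1$ and to $0$ for $\xi\ge R$. Then $|\de_x^j(f-u_{0,n})|\le Ce^{-mR/2}w$. By Proposition \ref{prop:adm}(b), we may replace $\tau_n$ by $\tau[f]=\det(1+K)$, where $E:=X_{0,n}+R$.

Lemma \ref{lem:dich} applies to $f$ with $2\delta_0$ in place of $\delta$. It gives $\chi,\chi^*$ and a function $\tilde W$ with $\tilde W(0)=0$. By the comparison principle, the positive kernels of $U_f(b,a)$ and $U_{u_{0,n}}(b,a)$ agree up to a factor $e^{o(1)(b-a)}$. So \eqref{dich3} gives $\eps\tilde W(\cdot/\eps)\to W_0$ locally uniformly.

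\smallskip
\textbf{Step 2: reduction to rank one.} Set
\[
\mathfrak a(b):=e^{\tilde W(b)}\|\sA(b)\|_2,\qquad \mathfrak b(a):=e^{-\tilde W(a)}\|\sB(a)\|_2 .
\]
To bound $\mathfrak a(b/\eps)$, use \eqref{HS} with $p=\min\{p_-(b),0\}-\eta$, and let $\eta\to0$ after $n\to\infty$. This gives, uniformly for $b$ in compact sets,
\begin{equation}\label{up1}
\eps\log\mathfrak a(b/\eps)\le\Theta_1(b)+o(1).
\end{equation}
For large negative $b$, use \eqref{HS} with a small fixed $p<0$, together with $\tilde W'\ge m^2/2$. For large positive $b$, use it with $p=-b/6t$. We get
\begin{equation}\label{up2}
\mathfrak a(b/\eps)\le e^{-c|b|/\eps}\qquad\text{for }|b|\ge C .
\end{equation}
The same bounds hold for $\mathfrak b$, with $-\Theta_2$ in place of $\Theta_1$. Hence the integrals
\[
\psi:=-\int_\R\sA(b)f(b)\chi(b)\,db,\qquad \psi^*:=-\int_\R\sB(a)f(a)\chi^*(a)\,da
\]
converge in $L^2(0,\infty)$. Let $\tilde K:=K-\psi\otimes\psi^*$.

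In the double integral defining $\tilde K$, the middle factor is $U_f(b,a)-\chi(b)\otimes\chi^*(a)$ for $a<b$, and $-\chi(b)\otimes\chi^*(a)$ for $a>b$. For small $\delta_0$, Lemma \ref{lem:dich} bounds its norm in both cases by $C\exp(\tilde W(b)-\tilde W(a)-\varrho(b-a)_+)$. Therefore
\begin{equation}\label{rem}
\|\tilde K\|_1\le C\int\mathfrak a(s)\mathfrak b(s)\,ds+C\iint\mathfrak a(b)\mathfrak b(a)e^{-\varrho(b-a)_+}da\,db\le e^{(\mathcal E(z)+o(1))/\eps}\to0 .
\end{equation}

\smallskip
\textbf{Step 3: the function $\psi$.} Let $\mathcal U$ be a small compact neighbourhood of the set of maximizers of $\Theta_1$. For $\eps b\in\mathcal U$, let $p=p(b)$ and $D=D(b)$ be the quantities $p_-(b)$ and $D(b)$ of the pair $(X_{0,n},W_{0,n})$ at the point $z_n$. They converge uniformly to their limiting values after rescaling. By Lemma \ref{lem:geom}(a) and $x>X_*$, we may assume
\[
m/4\le-p\le(M+3\gamma)/4,\qquad \sqrt D\ge c/\eps .
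\]

Write $\hat z:=(t_n,x_n-X_{0,n}(b),-b)$. In \eqref{A}, integrate along the vertical line through $p$. At $\hat z$, the linear term in \eqref{taylor} vanishes, and the coefficient of $-\nu^2$ is $\sqrt D$. After the substitution $\nu\mapsto D^{-1/4}\nu$, we find for real $\sigma'$ that
\begin{equation}\label{saddle}
A\big(\hat z+\zeta+(0,\sigma',0)\big)=(4\pi\sqrt D)^{-1/2}\,e^{\theta_p(\hat z)+\theta_p(\zeta)+p\sigma'}\,\mathcal J .
\end{equation}
Here $|\mathcal J|\le C$ for all $\sigma'$, and $\mathcal J\to1$ uniformly for $|\sigma'|\le2R$, because $RD^{-1/4}\to0$. We shall use this with $\sigma'=\sigma-\xi$.

Next we check that there is no cancellation in
\[
\mathfrak m(b):=-\int_\R e^{-p\xi}f\chi\,dx'.
\]
The contribution of $\ph_*$ has a nonnegative integrand, and by \eqref{dich1} it is at least $ce^{\tilde W(b)}$. Since $0<-p<\gamma$ with uniform margins, the Cauchy--Schwarz inequality bounds the contribution of $|g|$ by $C\delta_0e^{\tilde W(b)}$. For small $\delta_0$ we get
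\[
ce^{\tilde W(b)}\le\mathfrak m(b)\le e^{\tilde W(b)+CR},\qquad \int e^{-p\xi}|f|\chi\,dx'\le3\mathfrak m(b),\qquad \int_{\xi<-R}e^{-p\xi}|f|\chi\,dx'=o(1)\mathfrak m(b).
\]
Combined with \eqref{saddle}, these bounds give, uniformly for $\eps b\in\mathcal U$,
\[
-\sA(b)f(b)\chi(b)=\mathfrak n(b)\big(e^{\theta_p(\zeta)+p\sigma}+o_{L^2(0,\infty)}(1)\big),\qquad \mathfrak n(b):=(4\pi\sqrt D)^{-1/2}e^{\theta_p(\hat z)}\mathfrak m(b)>0 .
\]

Moreover, $\eps\log\mathfrak n(b/\eps)\to\Theta_1(b)$ uniformly on $\mathcal U$. Let $\Lambda_n^{(1)}:=\int_{\mathcal U/\eps}\mathfrak n(b)\,db$. Then $\eps\log\Lambda^{(1)}_n\to S_1(z)$, and the probability measures $\mathfrak n(b)\,db/\Lambda_n^{(1)}$ concentrate on the maximizers after rescaling. Along a subsequence, their images under $b\mapsto p(b)$ converge to a probability measure $\mu_1$ on $\K_1(z)$. By \eqref{up1} and \eqref{up2}, the complement of $\mathcal U$ contributes $o(\Lambda_n^{(1)})$ to $\psi$. Thus, in $L^2(0,\infty)$,
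\[
\frac{\psi}{\Lambda_n^{(1)}}\to\int e^{\theta_k(\zeta)+k\sigma}\mu_1(dk),\qquad \frac{\psi^*}{\Lambda_n^{(2)}}\to\int e^{-\theta_l(\zeta)-l\sigma}\mu_2(dl).
\]
The second limit follows by reflection, with $\eps\log\Lambda_n^{(2)}\to-S_2(z)$.

\smallskip
\textbf{Step 4: conclusion.} Set $\Lambda_n:=\Lambda_n^{(1)}\Lambda_n^{(2)}$. By \eqref{rem} and Step 3,
\[
\det(1+K)=\det(1+\tilde K)\big(1+\langle\psi^*,(1+\tilde K)^{-1}\psi\rangle\big)=1+\Lambda_nQ(\zeta)+o(1+\Lambda_n).
\]
Both sides are holomorphic in the $x$-component of $\zeta$, so the estimate may be differentiated in $x$. On real compact sets, $1+\Lambda_nQ$ is comparable to $1+\Lambda_n$. This proves \eqref{asym}.

If $x>X$, then $\Lambda_n\to0$ and $\|K\|_1\to0$. Increasing $x_n$ replaces $K$ by a compression of itself, which does not increase the trace norm. The bound in Proposition \ref{prop:adm}(b) is also uniform on the half line. This proves the last statement.
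\end{proof}

\begin{lemma}\label{lem:crest}
Let $\eps_n(t_n,y_n)\to(t,y)$ with $t>0$, and write $X=X(t,y)$.
\begin{enumerate}[label=\rm(\alph*)]
\item On the half line $\eps_nx\ge X-c_0t$, the functions $u_n(t_n,\cdot,y_n)$ are uniformly bounded for large $n$, and $\tau_n(t_n,\cdot,y_n)=2$ has exactly one root $\alpha_n$. Moreover $\eps_n\alpha_n\to X$.
\item Let $\eps_nx_n\to x_0\le X$. Suppose that the points $(t,x,y)$ with $x_0\le x\le X$ are good, and that at all of them $\K_j=\{\ka_j\}$ for the same $\ka_1,\ka_2$. Then, with $\lambda=(\ka_2-\ka_1)/2$,
\[
\sup_{x\ge x_n}\big|u_n(t_n,x,y_n)-\ph^\lambda(x-\alpha_n)\big|\to0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Proposition \ref{prop:main} applies to every sequence of points in the regions considered, so the estimates below are uniform.

(a) The bound on $u_n$ follows from \eqref{asym}. We have $\tau_n\to1$ at points whose rescaled limit lies to the right of $X$, and $\tau_n\to\infty$ at good points to the left of $X$. So roots exist, and they all satisfy $\eps_nx\to X$. Since $Q_x\le-mQ$, we have $\de_x\log\tau_n\le-m/2+o(1)$ at each root. Hence the root is unique.

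(b) We may assume $x_n\le\alpha_n$. Let $\pi_n:=1/\tau_n(t_n,\cdot,y_n)$. By Proposition \ref{prop:main}, uniformly for $x\ge x_n$,
\[
0<\pi_n\le1+o(1),\qquad \pi_n'=2\lambda\pi_n(1-\pi_n)+o(1),\qquad u_n=-8\lambda^2\pi_n(1-\pi_n)+o(1).
\]
Also $\pi_n(\alpha_n)=\frac12$. For the logistic equation, $1$ is attracting as $x$ increases and $0$ is attracting as $x$ decreases. So $\pi_n-(1+e^{-2\lambda(x-\alpha_n)})^{-1}\to0$ uniformly for $x\ge x_n$, and the claim follows.
\end{proof}

By compactness of $\Pc$, any sequence of $\delta_0$-modulated solitons satisfies \eqref{blow} along a subsequence, after translations. We apply Lemma \ref{lem:crest}(a) with $\eps_n=1/t_n$ and argue by contradiction. Since $X$ is continuous in the data, we obtain
\begin{equation}\label{unif}
\sup_{u_0,\,y}\frac{|\alpha(t,y)-X(t,y)|}t\to0\qquad\text{as }t\to\infty .
\end{equation}
In the same way, for $t$ larger than a uniform constant, $\alpha$ is the only root of $\tau=2$ in $x\ge X-c_0t/2$, and $u$ is uniformly bounded there. In particular $\alpha$ is continuous for such $t$.

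\section{Proofs of the main results}\label{sec:proofs}

Except in the proof of Corollary \ref{corD}, we take $\varrho=m^2/2$.

\subsection{Proof of Theorem \ref{thmA}}
By \eqref{dich1} and $\delta_\eps\to0$, condition \eqref{blow} holds along every sequence $\eps\to0$, with $X_0'=-(\ka_1^0+\ka_2^0)$ and $W_0'=-\ka_1^0\ka_2^0$. Part (a) is then Lemma \ref{lem:crest}(a).

Apply Proposition \ref{prop:main} at $z_\eps$, where $\tau=2$. It gives $\Lambda_nQ(0)\to1$. So every subsequential limit of $\tau^\eps(z_\eps+\cdot)$, with two $x$-derivatives, has the form
\begin{equation}\label{limit}
1+\iint e^{\theta_k-\theta_l}\,\mu(dk,dl)
\end{equation}
for a probability measure $\mu$ on $\K_1(t,y)\times\K_2(t,y)$. At a point of continuity both sets are singletons, by Proposition \ref{prop:ler}(a). This proves (b).

At any other point outside the countable set of Proposition \ref{prop:ler}(b), one set is a singleton and the other has two elements. So $\K_1\times\K_2=\{(\ka_1^-,\ka_2^-),(\ka_1^+,\ka_2^+)\}$, and the corresponding values $\lambda^\pm$ are different.

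Let $h_\eps(y')$ be the value of $-\de_x\log\tau^\eps$ on the crest, at time $t/\eps$ and ordinate $y'/\eps$. This is a continuous function of $y'$. By \eqref{limit}, it converges to $\lambda(t,y')$ at every point of continuity. There are such points arbitrarily close to $y$ on both sides. The intermediate value theorem and a diagonal argument give $y_\eps$ with $\eps y_\eps\to y$ and $h_\eps(\eps y_\eps)=(\lambda^-+\lambda^+)/2$. For this choice, the two atoms of $\mu$ in \eqref{limit} must both have mass $\frac12$. This proves (c).\qed

\subsection{Proof of Corollary \ref{corB}}
Fix $\eps$, and let $\Sigma:=\R\times[0,1/\eps]$. The datum, and hence the solution, is invariant under translation by the vector $\mathbf e:=\eps^{-1}(X_0(1)-X_0(0),1)$. We first claim that
\begin{equation}\label{L2}
\|u^\eps(t')\|_{L^2(\Sigma)}\le\|u_0^\eps\|_{L^2(\Sigma)}\qquad\text{for all }t'>0 .
\end{equation}
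Let $f_N\in C_c^\infty$ be obtained by cutting off $u_0^\eps$ smoothly outside $\{|\eps y|\le N,\ |\xi|\le N\}$. We can arrange that $\|f_N\|_{L^2}^2\le(2N+2)\|u_0^\eps\|^2_{L^2(\Sigma)}$.

Let $\Omega\subset\Sigma$ be compact. By Proposition \ref{prop:adm}(a), the solution with datum $f_N$ differs from $u^\eps$ at time $t'$ by $o(1)$ on $\Omega+j\mathbf e$, uniformly for integers $|j|\le N-\sqrt N$. Use the conservation of its $L^2$ norm, divide by $2N$, and let $N\to\infty$. We get $\|u^\eps(t')\|_{L^2(\Omega)}\le\|u_0^\eps\|_{L^2(\Sigma)}$, which proves \eqref{L2}.

So the rescaled and recentred solution in the statement has squared norm at most $\frac{16}3\int_0^1\lambda_0^3$ in $L^2(\R\times[0,1])$. By Theorem \ref{thmA}(b), it converges to $\ph^{\lambda(t,y)}(x)$ a.e., hence weakly. Expanding the square gives the inequality. The last assertion follows from Proposition \ref{prop:ler}(c) and \eqref{gas}.\qed

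\subsection{Proof of Theorem \ref{thmC}}
The first bound is \eqref{unif}. If the second failed for some $\eta$, it would fail for a sequence of data $u_{0,n}$, times $t_n\to\infty$ and constants $c_n\to0$. We may take $y_0=0$ and assume \eqref{blow} with $\eps_n=1/t_n$.

For a.e.\ $y\in[0,1]$, the sets $\K_j(1,y)$ of the limit pair are singletons. By upper semicontinuity, the parameter $\lambda_n(t_n,t_ny)$ of the $n$-th variational solution converges to $\lambda(1,y)$. By Lemma \ref{lem:crest}(b) with $x_0=X(1,y)$, the integrand at $t_ny$ tends to zero. It is uniformly bounded, by the remarks after \eqref{unif}. Dominated convergence gives a contradiction.\qed

\subsection{Proof of Corollary \ref{corD}}
Choose $m<1<M<\gamma$ and $\varrho<m^2$ so that $4(1-\varrho)<\eta/2$.

(a) Suppose the claim fails for perturbations $g_n$ with $\delta_n\to0$, at times $t_n$ and, after translation, at $y=0$. If $t_n$ is bounded, Proposition \ref{prop:adm}(a),(d) gives a contradiction with $a=4t_n$. Otherwise we may assume $t_n\to\infty$. By \eqref{dich1}, \eqref{blow} holds with $\eps_n=1/t_n$ and limit $(0,s)$. Lemmas \ref{lem:good} and \ref{lem:crest}, with $x_0=\eta$, give a contradiction with $a=\alpha_n$.

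(b) The family $\log\|U_{\ph+g}(b,a)\|$ is stationary and subadditive. By Kingman's theorem and \eqref{dich3}, almost surely $W_0(y)/y\to\bar r$ as $y\to\pm\infty$, with a deterministic $\bar r=1+O(\delta)$. So \eqref{blow} holds along every sequence $\eps_n\to0$, with limit $(0,\bar rs)$. For small $\delta$ we have $0<4(\bar r-\varrho)<\eta<4\bar r$. Apply Lemmas \ref{lem:good} and \ref{lem:crest}(b) to any sequence $t_n\to\infty$ and any $|y_n|\le Lt_n$. The claim follows with $\bar\lambda=\sqrt{\bar r}$.\qed

\appendix

\section{Estimates for the Airy line ensemble}\label{app}

At a fixed ordinate $y'$, the curves in the definition of $I$ form a rescaled Airy point process. It is determinantal with a projection kernel, and its density at $x'$ is $n_t(x-x',y-y')$, where
\[
n_t(x,y):=T^{-1/3}\int_{T^{-1/3}(x+y^2/T)}^\infty\Ai(s)^2ds .
\]
Recall that $\int_s^\infty\Ai^2\sim|s|^{1/2}/\pi$ as $s\to-\infty$, and $\int_s^\infty\Ai^2\le Ce^{-s^{3/2}}$ for $s\ge0$. Hence, for every $a>0$ and $0<t\le t_0$,
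\begin{equation}\label{dens}
\sqrt T\,n_t(x,\sqrt T\eta)\le C_{a,t_0}e^{-a(x+\eta^2)},\qquad \lim_{t\to0}\sqrt T\,n_t(x,\sqrt T\eta)=\tfrac1\pi(x+\eta^2)_-^{1/2}.
\end{equation}

Write $I[f]=\int I_{y'}[f]\,dy'$, where $I_{y'}[f]$ is the sum of $f$ over the points at ordinate $y'$. Let $\varpi$ be a positive continuous probability density on $\R$. H\"older's inequality, followed by $\det(1+G)\le e^{\operatorname{tr}G}$ for self-adjoint $G\ge-1$, gives
\begin{equation}\label{HP}
\log\E e^{I[f]}\le\int\varpi\,\log\E e^{I_{y'}[f]/\varpi}\,dy'\le\iint\varpi\,(e^{f/\varpi}-1)\,n_t(x-x',y-y')\,dx'dy' .
\end{equation}
This holds when $f$ is bounded with compact support, and by monotone convergence when $f\ge0$.

\subsection{Proof of Lemma \ref{lem:mom}}
The statement on $\E I[w\mathbf 1_{|\cdot|>R}]$, and the boundedness of $\E I[w]$, follow from \eqref{dens} with $a=m/4$. For the exponential moments, the monotonicity of $w$ in $x$ allows us to assume $y=0$ and $x\le0$. We use \eqref{HP} with $\varpi(y')=\ell/(\pi(\ell^2+y'^2))$, and set
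\[
\beta':=\beta/\varpi,\qquad L(y'):=\log\E e^{\beta'I_{y'}[w]},\qquad d:=x+y'^2/T-M|y'| .
\]
Let $C_0$ be a large constant, depending on $\beta$.

Suppose $|y'|\ge C_0\ell$. Then $d\ge y'^2/2T$, so $d$ and $d/T$ are large, $\beta'\le C\beta d$, and $1/T\le2d$. The expected number of points with $x'-M|y'|\le d/2$ is at most $C\exp(-cd\sqrt{d/T})\le Ce^{-\beta'}$. At the other points $\beta'w\le1$, and they contribute at most $Cd^3e^{-md/4}$ to $\int(e^{\beta'w}-1)n_t\,dx'$. Hence $L(y')\le C$.

Suppose $|y'|\le C_0\ell$, so that $\beta'\le C\ell$. The bound $L(y')\le\beta'e^{\beta'}\E I_{y'}[w]$ completes the proof of (a). For (b), let $\mathcal N(s)$ be the number of Airy points above $-s$, for $s\ge0$. We claim that
\begin{equation}\label{count}
\log\E e^{\beta\mathcal N(s)}\le C(1+\beta+s)^3\qquad(\beta\ge0).
\end{equation}

The expectation equals $\prod_j(1+(e^\beta-1)s_j^2)$, where $s_j\le1$ are the singular values of the kernel $\Ai(\sigma+\sigma')$ on $(-s,\infty)\times(0,\infty)$. We have $|\Ai(\sigma)|\le Ce^{-\operatorname{Re}\sigma}$ for $|\operatorname{Im}\sigma|\le3$. On each of the first $k$ unit intervals in $\sigma$, replace the kernel by its Taylor polynomial in $\sigma$ of degree less than $k$. Elsewhere replace it by zero. This approximation has rank at most $k^2$, and by Cauchy's estimates its Hilbert--Schmidt error is at most $Ce^{s-k}$. So the left-hand side of \eqref{count} is at most $k^2\beta+Ce^{\beta+2(s-k)}$. Taking $k=\lceil1+\beta+s\rceil$ proves the claim.

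Now let $t\ge1$. The points with $\beta'w>1$ are counted by $\mathcal N(s)$ for some $s\le C\ell^2$. Separate them from the others by the Cauchy--Schwarz inequality. Use \eqref{count} for the former, and the second bound in \eqref{HP} for the latter. This gives $L(y')\le C\ell^C$, and (b) follows.\qed

\subsection{Proof of Proposition \ref{prop:airy}}

\textbf{Step 1: the determinant.} Let $\Gamma$ be the forward heat kernel on $\R^2$. For two points $\mathbf x_i=(x_i,y_i)$, set
\[
\mathcal M(\mathbf x_1,\mathbf x_2):=\int_0^\infty A(t,x+\sigma-x_1,y_1-y)\,A(t,x+\sigma-x_2,y-y_2)\,d\sigma .
\]
If $y_1>y_2$, the same integral over $\R$ equals $\Gamma(\mathbf x_1-\mathbf x_2)$, by \eqref{A} and Parseval's identity. By the second formula in \eqref{A}, $\mathcal M-\Gamma$ is therefore the extended Airy kernel in our coordinates, up to conjugation and transposition.

The moments of $I[f]$ are integrals of correlation functions at a.e.\ distinct ordinates. So its cumulants are
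\[
\mathcal C_n=(-1)^{n-1}(n-1)!\int\prod_{i=1}^nf(\mathbf x_i)\,(\mathcal M-\Gamma)(\mathbf x_i,\mathbf x_{i+1})\,d\mathbf x,\qquad \mathbf x_{n+1}:=\mathbf x_1 .
\]
The term containing only factors $\Gamma$ vanishes. On $L^2(\operatorname{supp}f)$, the operator $\mathcal M$ is trace class and $f\Gamma$ is a Volterra operator. Summing the series for small $\mu$, we get
\[
\tau[\mu f]=\det\big(1-(1+\mu f\Gamma)^{-1}\mu f\mathcal M\big).
\]
Both sides are entire in $\mu$, so the identity holds at $\mu=1$. Now $-(1+f\Gamma)^{-1}f=-f+f\Gamma_ff$, where $\Gamma_f$ is the kernel of $U_f$. The cyclic property of the determinant gives $\tau[f]=\det(1+K)$.

\smallskip
\textbf{Step 2: the equation.} The kernel $K(\sigma,\sigma')$ is real-analytic for $t>0$, and $\|K\|_1\to0$ as $x\to+\infty$. It satisfies
\[
K_x=(\de_\sigma+\de_{\sigma'})K,\qquad K_y=(\de_\sigma^2-\de_{\sigma'}^2)K,\qquad K_t=-4(\de_\sigma^3+\de_{\sigma'}^3)K,
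\]
and $\det(1+K)>0$ by Step 1. For a trace class kernel with these properties, $-2\de_x^2\log\det(1+K)$ solves \eqref{KP} for $t>0$; see \cite{Pop} and \cite[Theorem 1.3]{QRe}.

Apply this to $\mu f$ and expand in $\mu$. With $\mathcal D:=\de_x\de_t+\de_x^4+3\de_y^2$, the coefficients $v_n:=-2(-1)^n\de_x^2\mathcal C_n/n!$ satisfy
\begin{equation}\label{hier}
\mathcal Dv_n=3\de_x^2\sum_{k=1}^{n-1}v_kv_{n-k}\qquad(t>0).
\end{equation}

\smallskip
\textbf{Step 3: the initial values.} Let $0<t\le t_0$, and let $\mathfrak s$ be the integral of the density of the curves over $\operatorname{supp}f$. By \eqref{dens}, $\mathfrak s\le C_ae^{-ax}$ for every $a>0$, uniformly in $y$. By \eqref{HP}, $\log\E e^{\mu I[|f|]}\le C\mu\mathfrak s$ for $0\le\mu\le1$. Taking $\mu=1/(1+\mathfrak s)$, we get $\E|I[f]|^k\le C_k\mathfrak s(1+\mathfrak s)^{k-1}$. Hence $|\mathcal C_n|\le C_ne^{-x}$.

As $t\to0$, \eqref{dens} gives
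\[
\mathcal C_1\to\frac12\int(x'-x)_+f(x',y)\,dx' .
\]
Apply \eqref{HP} to $\pm f$, let $t\to0$, and then choose $\varpi$ with $\varpi(y)$ arbitrarily large. We obtain $\limsup_{t\to0}\log\E e^{\pm(I[f]-\mathcal C_1)}\le0$. So $\E\cosh(I[f]-\mathcal C_1)\to1$, and $\mathcal C_n\to0$ for $n\ge2$. Consequently $e^xv_n$ is bounded in $W^{-2,\infty}(\R^2)$. As $t\to0$, it converges in $\mathcal S'$ to $e^xf$ if $n=1$, and to zero otherwise.

\smallskip
\textbf{Step 4: identification.} Let $\tilde v_n\in C([0,t_0];H^\infty)$ be the Taylor coefficients in $\mu$ of the solution of \cite{Bou} with datum $\mu f$. They are given by Duhamel's formula. They satisfy \eqref{hier}, with the same initial values as $v_n$.

On $e^{px+i\eta y}$ the linear flow acts by $e^{t\Omega}$, where $\Omega:=-p^3+3\eta^2/p$. We have $\operatorname{Re}\Omega\le1$ for $-1\le\operatorname{Re}p<0$. By the Paley--Wiener theorem, the linear flow preserves $H^\infty\cap e^{-x}H^\infty$ for positive times. By induction, $e^x\tilde v_n\in C([0,t_0];H^\infty)$.

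Suppose $v_k=\tilde v_k$ for $k<n$. Then $h:=e^x(v_n-\tilde v_n)$ is a continuous curve of tempered distributions that vanishes at $t=0$, and $\mathcal D(e^{-x}h)=0$. On the Fourier side this reads $\de_t\hat h=\Omega\hat h$, with $p=i\xi-1$. This symbol is smooth, so $h=0$.

Thus $-2\de_x^2\log\tau[\mu f]$ and the solution with datum $\mu f$ have the same Taylor series at $\mu=0$. Both are real-analytic in $\mu\in\R$, so they agree at $\mu=1$.\qed

\begin{thebibliography}{99}
\bibitem{ABW} M. J. Ablowitz, G. Biondini, Q. Wang, \emph{Whitham modulation theory for the Kadomtsev--Petviashvili equation}, Proc. R. Soc. A 473 (2017).
\bibitem{AKK} I. A. Anders, V. P. Kotlyarov, E. Ya. Khruslov, \emph{Curved asymptotic solitons of the Kadomtsev--Petviashvili equation}, Theoret. Math. Phys. 99 (1994).
\bibitem{BCR} A. Borodin, I. Corwin, D. Remenik, \emph{Multiplicative functionals on ensembles of non-intersecting paths}, Ann. Inst. H. Poincar\'e Probab. Statist. 51 (2015).
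\bibitem{Bou} J. Bourgain, \emph{On the Cauchy problem for the Kadomtsev--Petviashvili equation}, Geom. Funct. Anal. 3 (1993).
\bibitem{BG} A. Bressan, P. Goatin, \emph{Stability of $L^\infty$ solutions of Temple class systems}, Differential Integral Equations 13 (2000).
\bibitem{CH} I. Corwin, A. Hammond, \emph{Brownian Gibbs property for Airy line ensembles}, Invent. Math. 195 (2014).
\bibitem{DDV} S. Das, D. Dauvergne, B. Vir\'ag, \emph{Upper tail large deviations of the directed landscape}, arXiv:2405.14924.
\bibitem{GH} S. Ganguly, M. Hegde, \emph{Sharp upper tail behavior of line ensembles via the tangent method}, arXiv:2208.08922.
\bibitem{GKP} T. Grava, C. Klein, G. Pitton, \emph{Numerical study of the Kadomtsev--Petviashvili equation and dispersive shock waves}, Proc. R. Soc. A 474 (2018).
\bibitem{HP} J. H\'uska, P. Pol\'a\v cik, \emph{Exponential separation and principal Floquet bundles for linear parabolic equations on $\R^N$}, Discrete Contin. Dyn. Syst. 20 (2008).
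\bibitem{KP} B. B. Kadomtsev, V. I. Petviashvili, \emph{On the stability of solitary waves in weakly dispersive media}, Sov. Phys. Dokl. 15 (1970).
\bibitem{KPV} C. E. Kenig, G. Ponce, L. Vega, \emph{A bilinear estimate with applications to the KdV equation}, J. Amer. Math. Soc. 9 (1996).
\bibitem{Khr} E. Ya. Khruslov, \emph{Asymptotics of the solution of the Cauchy problem for the Korteweg--de Vries equation with initial data of step type}, Math. USSR-Sb. 28 (1976).
\bibitem{Miles} J. W. Miles, \emph{Resonantly interacting solitary waves}, J. Fluid Mech. 79 (1977).
\bibitem{Miz1} T. Mizumachi, \emph{Stability of line solitons for the KP-II equation in $\R^2$}, Mem. Amer. Math. Soc. 238 (2015).
\bibitem{Miz2} T. Mizumachi, \emph{Stability of line solitons for the KP-II equation in $\R^2$, II}, Proc. Roy. Soc. Edinburgh Sect. A 148 (2018).
\bibitem{Miz3} T. Mizumachi, \emph{The phase shift of line solitons for the KP-II equation}, arXiv:1808.00809.
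\bibitem{Miz4} T. Mizumachi, \emph{Spectral stability of resonant Y-solitons for the KP-II equation}, arXiv:2610.16378.
\bibitem{MT} T. Mizumachi, N. Tzvetkov, \emph{Stability of the line soliton of the KP-II equation under periodic transverse perturbations}, Math. Ann. 352 (2012).
\bibitem{MST} L. Molinet, J.-C. Saut, N. Tzvetkov, \emph{Global well-posedness for the KP-II equation on the background of a non-localized solution}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011).
\bibitem{Neu} J. C. Neu, \emph{Singular perturbation in the physical sciences}, Amer. Math. Soc., 2015.
\bibitem{OS} L. A. Ostrovsky, V. I. Shrira, \emph{Instability and self-refraction of solitons}, Sov. Phys. JETP 44 (1976).
\bibitem{Pom} L. Pompili, \emph{On the B\"acklund transform and the stability of the line soliton of the KP-II equation on $\R^2$}, arXiv:2412.12530.
\bibitem{Pop} C. P\"oppe, \emph{General determinants and the $\tau$ function for the Kadomtsev--Petviashvili hierarchy}, Inverse Problems 5 (1989).
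\bibitem{PS} M. Pr\"ahofer, H. Spohn, \emph{Scale invariance of the PNG droplet and the Airy process}, J. Stat. Phys. 108 (2002).
\bibitem{QRe} J. Quastel, D. Remenik, \emph{KP governs random growth off a one dimensional substrate}, Forum Math. Pi 10 (2022); arXiv:1908.10353.
\bibitem{QRo} J. Quastel, C. A. Rodriguez, \emph{Airy path integral representation for the Kadomtsev--Petviashvili equation}, arXiv:2611.31500.
\bibitem{RHB} S. Ryskamp, M. A. Hoefer, G. Biondini, \emph{Modulation theory for soliton resonance and Mach reflection}, Proc. R. Soc. A 478 (2022).
\bibitem{RMBH} S. Ryskamp, M. D. Maiden, G. Biondini, M. A. Hoefer, \emph{Evolution of truncated and bent gravity wave solitons: the Mach expansion problem}, J. Fluid Mech. 909 (2021).
\bibitem{Ser} D. Serre, \emph{Systems of conservation laws 2}, Cambridge University Press, 2000.
\bibitem{Tem} B. Temple, \emph{Systems of conservation laws with invariant submanifolds}, Trans. Amer. Math. Soc. 280 (1983).
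\bibitem{WH} J. Wang, M. A. Hoefer, \emph{Modulation theory of Y- and X-wave Kadomtsev--Petviashvili solitons}, arXiv:2610.31425.
\bibitem{Wu} D. Wu, \emph{Stability of Kadomtsev--Petviashvili multi-line solitons}, Nonlinearity 38 (2025).
\end{thebibliography}

\end{document}
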